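\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm,geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\vr}{\varrho}
\newcommand{\vu}{\bm u}
\newcommand{\vv}{\bm v}
\newcommand{\vm}{\bm m}
\newcommand{\vp}{\bm\varphi}
\newcommand{\vps}{\bm\psi}
\newcommand{\Of}{\Omega^f}
\newcommand{\Os}{\Omega^s}
\newcommand{\tor}{\mathbb T^d}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\fB}{\mathfrak B}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\dxdt}{\,{\rm d}x\,{\rm d}t}
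\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\begin{document}

\title{Penalization and global weak solutions of the compressible Navier--Stokes system with a non-monotone pressure in bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If the pressure of a barotropic fluid fails to be monotone at arbitrarily large densities, global weak solutions with large data are known from a theorem of Bresch and Jabin. That theorem is set on the torus and restricts the growth of $p'$. In this paper we remove both restrictions. We prove existence in every bounded Lipschitz domain with the no-slip condition, for every locally Lipschitz pressure comparable to $\vr^\gamma$ at infinity, with $\gamma\ge 9/5$ in three dimensions and $\gamma>3/2$ in two. The domain is embedded into a torus and the wall is replaced by a friction term. The penalized problem is approximated by a Fourier method that needs neither artificial diffusion nor artificial pressure. Its solutions generate a dissipative weak solution of the Dirichlet problem, and a relative entropy argument shows that the density does not oscillate. An example shows that this last step fails for H\"older continuous pressures.
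\end{abstract}

\section{Introduction}

Let $\Of\subset\R^d$, $d=2,3$, be a bounded Lipschitz domain filled with a viscous barotropic fluid. The density $\vr$ and the velocity $\vu$ obey
\begin{subequations}\label{pde}
\begin{align}
\partial_t\vr+\Div(\vr\vu)&=0,\\
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)&=\Div\bS(\nabla\vu),\\
\vu|_{\partial\Of}=0,\qquad (\vr,\vr\vu)(0,\cdot)&=(\vr_0,\vr_0\vu_0),
\end{align}
\end{subequations}
where $\bS(\nabla\vu)=\mu(\nabla\vu+\nabla^t\vu-\frac2d\Div\vu\,\mathbb I)+\lambda\Div\vu\,\mathbb I$, $\mu>0$, $\lambda\ge0$. Thus $\Div\bS=\mu\Delta\vu+\nu\nabla\Div\vu$ with $\nu=\lambda+\frac{d-2}{d}\mu$, and we put $\mu_*=\mu+\nu$.

The pressure is a continuous function on $[0,\infty)$, normalized by $p(0)=0$. We assume that
\begin{equation}\label{P1}
c^{-1}r^\gamma-c\le p(r)\le c\,(1+r^\gamma)\qquad\text{for some } c>0,\ \gamma>\tfrac32,
\end{equation}
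and that for every compact interval $I\subset(0,\infty)$ there is $L_I\ge0$ such that
\begin{equation}\label{P2}
r\mapsto p(r)+L_I\,r\quad\text{is non-decreasing on } I.
\end{equation}
Any locally Lipschitz function satisfies \eqref{P2}, and no bound on $L_I$ is imposed. The pressure potential
\[
\cP(r)=r\int_1^r\frac{p(y)}{y^2}\,{\rm d}y,\qquad \cP(0)=0,
\]
is continuous and satisfies \eqref{P1} with another constant. It need not be convex. The initial data are only required to have finite energy:
\begin{equation}\label{ic}
0\le\vr_0\in L^\gamma(\Of),\quad \vr_0\not\equiv0,\quad
E_0:=\int_{\Of}\Big(\frac12\vr_0|\vu_0|^2+\cP(\vr_0)\Big)\dx<\infty .
\end{equation}

The existence theory of Lions \cite{Lions} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} uses the monotonicity of $p$ to exclude oscillations of the density. Feireisl \cite{F02} allowed $p'$ to be negative on a bounded set of densities. Laws that are unstable at arbitrarily large densities were first treated by Bresch and Jabin \cite{BJ}. They work on the torus and assume, besides the two-sided bound in \eqref{P1}, that
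\begin{equation}\label{BJ}
|p'(r)|\le C r^{\tilde\gamma-1},\qquad \gamma>\big(\max\{2,\tilde\gamma\}+1\big)\frac{d}{d+2}.
\end{equation}
The developments of their method in \cite{BJW,CMZ} are periodic as well. Szlenk \cite{Szlenk} treated general pressures for the Stokes system, which has no inertia. In another direction, the exponent of the monotone law $p=a\vr^\gamma$ has recently been lowered to $\gamma>4/3$ on the three-dimensional torus \cite{HPZ}. To the best of our knowledge, existence under the no-slip condition has remained open for the class of Bresch and Jabin. For a law as simple as $p=\vr^2(2+\sin\vr)$, which violates \eqref{BJ}, it has been open on the torus too.

The aim of this paper is to settle both questions. We prove in Theorem~\ref{THM3} that \eqref{pde} has a global weak solution under \eqref{P1}--\eqref{ic}, provided that
\begin{equation}\label{P3}
\gamma\ge\tfrac95\ \text{ if } d=3,\qquad \gamma>\tfrac32\ \text{ if } d=2 .
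\end{equation}
This range contains all exponents $\gamma$ admitted by \eqref{BJ}.

We follow the strategy that Luk\'a\v{c}ov\'a-Medvi\v{d}ov\'a, She and Yuan \cite{LSY} used to analyse a finite volume method for $p=a\vr^\gamma$. After a rescaling, $\overline{\Of}\subset(0,1)^d$. We view $\Of$ as a subset of $\tor=(\R/\mathbb Z)^d$, put $\Os=\tor\setminus\overline{\Of}$, and replace the momentum equation by
\begin{equation}\label{ppde}
\partial_t(\vr\vu)+\Div(\vr\vu\otimes\vu)+\nabla p(\vr)=\Div\bS(\nabla\vu)-\frac{1_{\Os}}{\epsilon}\vu\quad\text{on }\tor .
\end{equation}
This penalization goes back to Angot, Bruneau and Fabrie \cite{ABF}; see \cite{FNS} for compressible fluids. As in \cite{LSY}, we discretize the penalized problem, let the discretization and penalty parameters vanish together, obtain a dissipative weak solution from stability and consistency, and remove its defect by a relative entropy argument.

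Two steps have to be done differently. First, diffusion in the continuity equation, whether numerical or artificial, produces energy where $p'<0$. On the torus we can avoid it altogether. We filter the inertia and the friction, and slave the high Fourier modes of $\vu$ to the pressure, in the spirit of nonlinear Galerkin methods \cite{MT}. Second, there is no strong solution to compare with. We therefore compare the approximate densities with one of their own weak limits. The resulting defect grows at a rate that depends only on that limit, and not on the oscillating values. Such a rate can be cut off even if it is not integrable.

Several tools are borrowed. The effective viscous flux identity and the comparison of $\vr$ with weak limits of its fractional powers are due to Lions \cite{Lions}. The description of density oscillations by Young measures appears in \cite{Serre,PS}. Ratios of two transported densities are used in \cite{VWY}, and logarithmic functionals for transport equations in \cite{CDL}. Our cut-offs play the role of the transported weights of \cite{BJ}.

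The paper is organized as follows. Section~\ref{sec-DW} defines the two notions of solution, and Section~\ref{sec-scheme} introduces the scheme. Its weak convergence is proved in Section~\ref{sec-conv}. Section~\ref{sec-strong} contains the relative entropy argument and the main theorem, and Section~\ref{sec-ex} gives examples. Technical proofs are collected in the appendices.

\section{Dissipative weak solution}\label{sec-DW}

Fix $T>0$ and put $Q=(0,T)\times\tor$. Functions on $\Of$ are extended by zero. Everything below also applies to the periodic problem $\Of=\tor$, $\Os=\emptyset$. We use the class of renormalizations
\[
\fB=\Big\{b\in C^1([0,\infty))\ \Big|\ \norm{b}_{\fB}:=\sup_{r\ge0}\big(|b(r)|+r|b'(r)|\big)<\infty\Big\}.
\]
For $0<\theta<1$ the functions
\begin{equation}\label{bk}
b_k^\theta(r)=r\,(r+1/k)^{\theta-1}(1+r/k)^{-\theta},\qquad k\in\mathbb N,
\end{equation}
belong to $\fB$ and satisfy $0\le r(b_k^\theta)'\le b_k^\theta$. As $k\to\infty$, we have $b_k^\theta\uparrow r^\theta$ and $r(b_k^\theta)'\to\theta r^\theta$.

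Let $\cV=\{\cV_{t,x}\}_{(t,x)\in Q}$ be a measurable family of probability measures on $[0,\infty)\times\R$. The coordinates $(r,z)$ stand for the density and the divergence of the velocity. We write $\av{f}=\int f(r,z)\,{\rm d}\cV_{t,x}$.

\begin{Definition}[{\bf Dissipative weak solution}]\label{DW}
The pair $(\cV,\vu)$, with $\vr:=\av{r}$, is a dissipative weak (DW) solution of \eqref{pde} if it has the following properties.
\begin{itemize}
\item {\bf Integrability.} $\vu\in L^2(0,T;W^{1,2}_0(\Of;\R^d))$, $\vr=0$ in $(0,T)\times\Os$, and
\[
\av{r^\gamma},\ \vr|\vu|^2\in L^\infty(0,T;L^1(\tor)),\qquad \av{z^2}\in L^1(Q),\qquad \av{z}=\Div\vu .
\]
\item {\bf Energy inequality.} For a.e.\ $\tau\in(0,T)$,
\begin{equation}\label{dwE}
\int_{\Of}\Big(\frac12\vr|\vu|^2+\av{\cP(r)}\Big)(\tau)\dx+\int_0^\tau\!\!\int_{\Of}\bS(\nabla\vu):\nabla\vu\dxdt\le E_0 .
\end{equation}
\item {\bf Equation of continuity.} For $b(r)=r$ and for all $b\in\fB$,
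\begin{equation}\label{dwC}
\int_Q\Big(\av{b}\partial_t\phi+\av{b}\vu\cdot\nabla\phi+\av{(b-rb')z}\phi\Big)\dxdt=-\int_{\tor}b(\vr_0)\phi(0)\dx
\end{equation}
whenever $\phi\in C_c^\infty([0,T)\times\tor)$.
\item {\bf Momentum equation.} For all $\vp\in C_c^\infty([0,T)\times\Of;\R^d)$,
\begin{multline}\label{dwM}
\int_Q\Big(\vr\vu\cdot\partial_t\vp+\vr\vu\otimes\vu:\nabla\vp+\av{p(r)}\Div\vp-\bS(\nabla\vu):\nabla\vp\Big)\dxdt\\
=-\int_{\Of}\vr_0\vu_0\cdot\vp(0)\dx .
\end{multline}
\item {\bf Effective viscous flux.} For every $b\in\fB$,
\begin{equation}\label{dwF}
\av{(p(r)-\mu_*z)\,b(r)}=\av{p(r)-\mu_*z}\av{b(r)}\quad\text{a.e.\ in }(0,T)\times\Of .
\end{equation}
\end{itemize}
\end{Definition}

\begin{Definition}[{\bf Weak solution}]\label{WS}
The pair $(\vr,\vu)$ is a weak solution of \eqref{pde} if the first four items of Definition~\ref{DW} hold with $\av{f}$ replaced by $f(\vr,\Div\vu)$.
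\end{Definition}

\begin{Remark}
Definition~\ref{WS} describes the usual renormalized weak solution of finite energy. In the terminology of \cite{LSY}, the Reynolds defect of a DW solution is $(\av{p}-p(\vr))\mathbb I$. Here it has no sign and is not controlled by the energy defect. For this reason we keep the whole measure $\cV$ and include \eqref{dwF} in the definition.
\end{Remark}

\section{Approximation scheme}\label{sec-scheme}

\subsection{Fourier discretization}

Let $\Pi$ be the orthogonal projection onto the Fourier modes with $\max_j|k_j|<N$, and let $X_N$ be the space of real vector fields spanned by these modes. Let $J$ be the Fej\'er operator, with symbol $\prod_j(1-|k_j|/N)_+$. It is symmetric, commutes with derivatives, satisfies $J=J\Pi$, and is invertible on $X_N$. It is the convolution with a probability density, hence a contraction in every $L^s(\tor)$. The mass of this density outside a ball of radius $\delta$ is at most $C/(N\delta)$. Therefore
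\begin{equation}\label{tail}
\norm{J\vp}_{L^\infty(\Os)}\le \frac{C_K}{N}\norm{\vp}_{L^\infty}\qquad\text{if $\vp$ vanishes outside a compact set } K\subset\Of .
\end{equation}
For smooth $\vp$, the Fourier series gives $\norm{J\vp-\vp}_{C^1}\le C_{\vp}/N$.

We choose $p_N\in C^1([0,\infty))$ with $\sup|p_N-p|\le1/N$. The corresponding potential $\cP_N$ satisfies $|\cP_N(r)-\cP(r)|\le|r-1|/N$. We also choose penalty parameters $\epsilon=\epsilon_N\in(0,1]$ with
\begin{equation}\label{eps}
\epsilon_N\to0,\qquad \omega_N:=(N^2\epsilon_N)^{-1/2}\to0 .
\end{equation}
We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $N$.

\subsection{Fourier method for the penalized problem}

\begin{Definition}[{\bf Fourier method}]
The pair $(\vr_N,\vu_N)$ is an approximate solution if, with $\vv_N=J\vu_N$ and $\vm_N=\vr_N\vv_N$, the equations
\begin{subequations}\label{S}
\begin{align}
\partial_t\vr_N+\Div(\vr_N\vu_N)&=0,\label{SC}\\
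J\Big[\partial_t\vm_N+\Div(\vm_N\otimes\vu_N)+\frac{1_{\Os}}{\epsilon}\vv_N\Big]+\nabla p_N(\vr_N)&=\Div\bS(\nabla\vu_N)\label{SM}
\end{align}
hold in $Q$, together with
\begin{equation}\label{SI}
\vr_N(0)=J\vr_0+1/N,\qquad \Pi\vm_N(0)=J(\vr_0\vu_0).
\end{equation}
\end{subequations}
Here $\Div(\vm\otimes\vu)_i=\sum_j\partial_j(m_iu_j)$.
\end{Definition}

Since $\vr_N(0)>0$, condition \eqref{SI} determines $\vv_N(0)\in X_N$. The velocity $\vu_N$ does not lie in $X_N$. Its high modes follow from \eqref{SM}, and
\begin{equation}\label{slave}
\vu_N=J^{-1}\vv_N+\mu_*^{-1}\nabla\Delta^{-1}(I-\Pi)p_N(\vr_N).
\end{equation}
This formula uses that $\Pi$ commutes with the gradient and with the viscous operator. It is our reason for moving the problem to the torus.

\begin{Lemma}[Solvability]\label{lm_ex}
Problem \eqref{S} has a solution on $[0,T]$ with
\[
\inf_Q\vr_N>0,\quad \vr_N\in L^\infty(0,T;W^{1,4}),\quad \vu_N\in L^\infty(0,T;W^{2,4}),\quad \vv_N\in C^1([0,T];X_N).
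\]
\end{Lemma}

The proof is given in Appendix~\ref{app-ex}. With this regularity the chain rule applies, and for every $b\in C^1((0,\infty))$
\begin{equation}\label{ren}
\partial_tb(\vr_N)+\Div(b(\vr_N)\vu_N)=\big(b(\vr_N)-\vr_Nb'(\vr_N)\big)\Div\vu_N .
\end{equation}

\section{Convergence}\label{sec-conv}

In this section we use \eqref{P1}, but neither \eqref{P2} nor \eqref{P3}. We put $q=2\gamma/(\gamma+1)$. Since $\gamma>3/2$, we have $q>6/5$, and the conjugate exponent satisfies $2<q'<6$.

\subsection{Stability}

\begin{Lemma}[Energy stability]\label{lm_E}
Let $E_N=\int_{\tor}(\frac12\vr_N|\vv_N|^2+\cP_N(\vr_N))\dx$. On any interval of existence,
\begin{equation}\label{E}
\frac{{\rm d}}{{\rm d}t}E_N+\int_{\tor}\big(\mu|\nabla\vu_N|^2+\nu|\Div\vu_N|^2\big)\dx+\frac1\epsilon\int_{\Os}|\vv_N|^2\dx=0 .
\end{equation}
Moreover, $\limsup_{N\to\infty}E_N(0)\le E_0$.
\end{Lemma}

\begin{proof}
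Multiply \eqref{SM} by $\vu_N$ and integrate. As $J$ is symmetric, the bracket is tested with $\vv_N$, which by \eqref{SC} gives the kinetic and the friction term. By \eqref{ren} with $b=\cP_N$, the pressure term equals $\frac{\rm d}{{\rm d}t}\int\cP_N(\vr_N)\dx$. This proves \eqref{E}.

The Cauchy--Schwarz inequality gives $|J(\vr_0\vu_0)|^2\le J\vr_0\cdot J(\vr_0|\vu_0|^2)$. Hence at $t=0$
\[
\int\vr_N|\vv_N|^2\dx=\int J(\vr_0\vu_0)\cdot\vv_N\dx\le\Big(\int\vr_0|\vu_0|^2\dx\Big)^{1/2}\Big(\int\vr_N|\vv_N|^2\dx\Big)^{1/2}.
\]
Finally, $\vr_N(0)\to\vr_0$ in $L^\gamma(\tor)$, so that $\int\cP_N(\vr_N(0))\dx\to\int\cP(\vr_0)\dx$.
\end{proof}

\begin{Lemma}[Uniform bounds]\label{lm_ub}
We have
\begin{align*}
\norm{\vr_N}_{L^\infty L^\gamma}+\norm{p_N(\vr_N)}_{L^\infty L^1}+\norm{\vr_N|\vv_N|^2}_{L^\infty L^1}+\norm{\vm_N}_{L^\infty L^q}&\lesssim1,\\
\norm{\vu_N}_{L^2W^{1,2}}+\norm{\vv_N}_{L^2W^{1,2}}+\norm{\vm_N\otimes\vu_N}_{L^2L^1}+\epsilon^{-1/2}\norm{\vv_N}_{L^2((0,T)\times\Os)}&\lesssim1 .
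\end{align*}
\end{Lemma}

\begin{proof}
The first line and the bounds on the gradients and on the friction follow from \eqref{E}, \eqref{P1} and H\"older's inequality. The fields $\vu_N$ and $\vv_N$ have the same spatial mean $\bar\vv$, and
\[
|\bar\vv|\int\vr_N\dx\le\int\vr_N|\vv_N|\dx+\norm{\vr_N}_{L^\gamma}\norm{\vv_N-\bar\vv}_{L^{\gamma'}}\lesssim1+\norm{\nabla\vu_N}_{L^2}.
\]
Since $\int\vr_N\dx\ge\int\vr_0\dx>0$, the full $W^{1,2}$ norms are bounded in $L^2(0,T)$. The bound on $\vm_N\otimes\vu_N$ follows from $q'<6$.
\end{proof}

\subsection{Consistency formulation}

Let $\vp$ be bounded and vanish for $x$ outside a compact set $K\subset\Of$. By \eqref{tail} and Lemma~\ref{lm_ub},
\begin{equation}\label{pen}
\norm{\frac1\epsilon\int_{\Os}\vv_N\cdot J\vp\dx}_{L^2(0,T)}\lesssim C_K\,\omega_N\norm{\vp}_{L^\infty}.
\end{equation}

\begin{Lemma}[Consistency formulation]\label{lm_cs}
For $\vp\in C_c^\infty([0,T)\times\Of;\R^d)$,
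\begin{multline*}
\int_Q\Big(\vm_N\cdot\partial_t\vp+\vm_N\otimes\vu_N:\nabla\vp+p(\vr_N)\Div\vp-\bS(\nabla\vu_N):\nabla\vp\Big)\dxdt\\
=-\int_{\Of}\vr_0\vu_0\cdot\vp(0)\dx+O(\omega_N).
\end{multline*}
For $\vp\in C_c^\infty(\Of;\R^d)$, the functions $t\mapsto\int\vm_N\cdot J\vp\dx$ are bounded in $W^{1,2}(0,T)$.
\end{Lemma}

\begin{proof}
Test \eqref{SM} with $\vp$ and move $J$ onto the test function. The friction is estimated by \eqref{pen}, and the second claim follows from Lemma~\ref{lm_ub}. By \eqref{SI}, the initial term is $\int\vr_0\vu_0\cdot J^2\vp(0)\dx$. Replacing $J$ by the identity and $p_N$ by $p$ costs $O(1/N)$, and $1/N\le\omega_N$.
\end{proof}

Next we consider the effective viscous flux $G_N=p_N(\vr_N)-\mu_*\Div\vu_N$, which is bounded in $L^1(Q)$. For $\Lambda\ge1$ let $\cK_\Lambda=\Lambda^2(\Lambda^2-\Delta)^{-1}$. The next estimate says that the high frequencies of $G_N$ are asymptotically uncorrelated with the density. Its proof is in Appendix~\ref{app-flux}.

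\begin{Lemma}[Flux estimate]\label{lm_flux}
There is $\kappa=\kappa(\gamma)>0$ such that for all $\zeta\in C_c^\infty((0,T)\times\Of)$, $b\in\fB$ and $\Lambda\ge1$
\begin{equation}\label{flux}
\Big|\int_Q\zeta\,G_N\,(I-\cK_\Lambda)b(\vr_N)\dxdt\Big|\le C_\zeta\norm{b}_{\fB}\big(\Lambda^{-\kappa}+N^{-\kappa}+\omega_N\big).
\end{equation}
\end{Lemma}

\begin{Lemma}[Equi-integrability of the pressure]\label{lm_equi}
The sequence $\vr_N^\gamma$ is equi-integrable on $(0,T)\times K$ for every compact $K\subset\Of$.
\end{Lemma}

\begin{proof}
Let $B$ be smooth and non-decreasing, with $B=0$ on $[0,1]$ and $B=1$ on $[2,\infty)$. Put $b_M(r)=B(r/M)$ for $M\ge1$. Then $\norm{b_M}_{\fB}$ does not depend on $M$, and $\norm{b_M(\vr_N)}_{L^\infty L^2}\lesssim M^{-\gamma/2}$. Since $W^{2,2}\subset L^\infty$,
\[
\norm{\cK_\Lambda b_M(\vr_N)}_{L^\infty(Q)}\lesssim\Lambda^2M^{-\gamma/2}.
\]
For $\zeta\ge0$, estimate \eqref{flux}, the $L^2$ bound on $\Div\vu_N$ and \eqref{P1} give
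\[
\limsup_{N\to\infty}\int_Q\zeta\,\vr_N^\gamma\,1_{\{\vr_N\ge2M\}}\dxdt\le C_\zeta\big(\Lambda^{-\kappa}+\Lambda^2M^{-\gamma/2}\big).
\]
Let $M\to\infty$ and then $\Lambda\to\infty$. Short time intervals near $0$ and $T$ contribute little because of the bound in $L^\infty L^\gamma$.
\end{proof}

\subsection{Weak convergence for the Dirichlet problem}

\begin{Theorem}[{\bf Weak convergence}]\label{THM1}
Assume \eqref{P1}, \eqref{ic} and \eqref{eps}. Along a subsequence, $(\vr_N,\Div\vu_N)$ generates a Young measure $\cV$ and $\vu_N\to\vu$ weakly in $L^2(0,T;W^{1,2}(\tor;\R^d))$. The pair $(\cV,\vu)$ is a DW solution of \eqref{pde}.
\end{Theorem}

\begin{proof}
The subsequence exists by Lemma~\ref{lm_ub}. Recall from \cite[Chapter 6]{Ped} that, for continuous $f$, the sequence $f(\vr_N,\Div\vu_N)$ converges weakly to $\av{f}$ if it is equi-integrable. If $f$ is only bounded below, the corresponding Fatou inequality holds. This gives $\av{z}=\Div\vu$ and the bounds on $\av{r^\gamma}$ and $\av{z^2}$. The sequence $\vv_N$ has the same weak limit as $\vu_N$, and it tends to zero in $L^2((0,T)\times\Os)$. As $\Of$ is Lipschitz, $\vu\in L^2(0,T;W^{1,2}_0(\Of;\R^d))$.

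\emph{Equation of continuity.} Let $b\in\fB$ or $b(r)=r$. By \eqref{ren} and the Arzel\`a--Ascoli theorem, $b(\vr_N)\to\av{b}$ in $C_{\rm weak}([0,T];L^\gamma)$. Since $L^\gamma$ is compactly embedded in $W^{-1,2}$, the convergence is strong in $L^2W^{-1,2}$. Hence $b(\vr_N)\vu_N\to\av{b}\vu$ and $\vm_N\to\vr\vu$ in the sense of distributions, and \eqref{dwC} follows from \eqref{ren}. In $\Os$ we have $\vu=0$ and $\vr_0=0$, so that $\vr=0$ there.

\emph{Momentum equation.} By the second part of Lemma~\ref{lm_cs}, $\vm_N\to\vr\vu$ in $C_{\rm weak}([0,T];L^q(\Of))$. As $q>6/5$, this convergence is strong in $L^2W^{-1,2}(\Of)$. Thus $\vm_N\otimes\vu_N\to\vr\vu\otimes\vu$ against test functions supported in $[0,T]\times\Of$. Lemmas~\ref{lm_cs} and \ref{lm_equi} now give \eqref{dwM}.

\emph{Effective viscous flux.} Let $b\in\fB$. Then $b(\vr_N)\to\av{b}$ in $C_{\rm weak}([0,T];L^2)$, and $\cK_\Lambda:L^2\to C(\tor)$ is compact. Hence $\cK_\Lambda b(\vr_N)\to\cK_\Lambda\av{b}$ uniformly. By Lemma~\ref{lm_equi} we may let $N\to\infty$ in \eqref{flux}:
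\[
\Big|\int_Q\zeta\Big(\av{(p-\mu_*z)b}-\av{p-\mu_*z}\cK_\Lambda\av{b}\Big)\dxdt\Big|\le C_\zeta\norm{b}_{\fB}\Lambda^{-\kappa}.
\]
As $\Lambda\to\infty$, $\cK_\Lambda\av{b}\to\av{b}$ boundedly and in measure. This proves \eqref{dwF}.

\emph{Energy inequality.} Integrate \eqref{E} over $(0,\tau)$, drop the friction, and average in $\tau$ against a non-negative weight. The function $(\vr,\vm)\mapsto|\vm|^2/\vr$ is convex and lower semicontinuous, and $\cP$ is bounded below. Letting $N\to\infty$ we obtain \eqref{dwE}, and with it the bound on $\vr|\vu|^2$.
\end{proof}

\section{Strong convergence and existence}\label{sec-strong}

\subsection{Relative entropy}

Let $(\cV,\vu)$ be a DW solution. We measure the oscillations of the density by
\[
a=\av{\sqrt r},\qquad H=\av{(\sqrt r-a)^2}=\vr-a^2 .
\]
For the solution of Theorem~\ref{THM1}, $H$ is the weak limit of $|\sqrt{\vr_N}-a|^2$, a relative entropy of Hellinger type. It vanishes exactly where $r=\vr$ holds $\cV_{t,x}$-almost surely. Note that
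\begin{equation}\label{dom}
\av{\sqrt r\,|z|}\le\vr^{1/2}\av{z^2}^{1/2}\in L^1(Q).
\end{equation}
The following lemma is the only place where \eqref{P2} is used.

\begin{Lemma}[Growth rate of oscillations]\label{lm_cov}
Assume \eqref{P1} and \eqref{P2}. For every compact interval $I\subset(0,\infty)$ there is $\Gamma_I$ such that
\[
\av{(\sqrt r-a)z}\ge-\Gamma_I H\qquad\text{a.e.\ on the set }\{a\in I\}.
\]
\end{Lemma}

\begin{proof}
Up to a null set, $\{a>0\}\subset(0,T)\times\Of$. Use \eqref{dwF} with $b=b_k^{1/2}$ from \eqref{bk} and let $k\to\infty$. The terms other than $\langle p\,b_k^{1/2}\rangle$ have finite limits by \eqref{dom}. Since $p\ge-c$, monotone convergence shows that $\av{p\sqrt r}$ is finite and that \eqref{dwF} holds for $b=\sqrt r$. As $\av{\sqrt r-a}=0$, this means
\[
\mu_*\av{(\sqrt r-a)z}=\av{(\sqrt r-a)\big(p(r)-p(a^2)\big)} .
\]
It remains to show that, for all $r\ge0$ and $a\in I$,
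\[
(\sqrt r-a)\big(p(r)-p(a^2)\big)\ge-C_I(\sqrt r-a)^2 .
\]
If $a/2\le\sqrt r\le2a$, this follows from \eqref{P2}. If $\sqrt r<a/2$, then $|p(r)-p(a^2)|$ is bounded and $|\sqrt r-a|\ge a/2$. If $\sqrt r>2a$, then $p(r)-p(a^2)\ge-c-p(a^2)$ and $\sqrt r-a\ge a$. The inequality follows in each case.
\end{proof}

The constant $\Gamma_I$ depends on the size of the mean $a$ only. Large values of $r$ in the support of $\cV_{t,x}$ do no harm, however irregular $p$ is there.

\begin{Theorem}[{\bf Absence of oscillations}]\label{THM2}
Assume \eqref{P1}--\eqref{ic}. Let $(\cV,\vu)$ be a DW solution with $\vr\in L^2(Q)$. Then $H=0$ a.e.\ in $Q$, and $(\vr,\vu)$ is a weak solution of \eqref{pde}.
\end{Theorem}

\begin{proof}
Take $b=b_k^{1/2}$ in \eqref{dwC} and let $k\to\infty$, using \eqref{dom}. Together with \eqref{dwC} for $b(r)=r$ we obtain, in the weak sense on $[0,T)\times\tor$,
\[
\partial_t\vr+\Div(\vr\vu)=0,\qquad\partial_ta+\Div(a\vu)=\tfrac12\av{\sqrt r\,z},\qquad(\vr,a)(0)=(\vr_0,\sqrt{\vr_0}).
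\]
The pair $(\vr,a)$ belongs to $L^2(Q)$ and takes values in the convex set $\mathcal C=\{a\ge0,\ a^2\le\vr\}$.

We introduce two cut-offs. For $R\ge1$, let $\xi_R\in C_c^1((-2R,2R))$ satisfy
\[
0\le\xi_R\le1,\qquad\xi_R=1\text{ on }[-R,R],\qquad|\xi_R'|\le2/R .
\]
For $0<\delta\le1/2$, let $\Psi_\delta\in C^1([0,1])$ satisfy
\[
\Psi_\delta=0\text{ on }[0,\delta^2],\qquad\Psi_\delta=1\text{ on }[\delta,1],\qquad0\le\eta\Psi_\delta'(\eta)\le2/|\log\delta| .
\]
With $\eta=H/\vr=1-a^2/\vr$, put
\[
\Phi(\vr,a)=\vr\,\xi_R(\log\vr)\,\Psi_\delta(\eta).
\]
This function is $C^1$ and compactly supported on $\mathcal C$, and $\Phi(\vr_0,\sqrt{\vr_0})=0$. A direct computation gives
\[
\partial_a\Phi=-2a\,\xi_R\Psi_\delta',\qquad
\Phi-\vr\,\partial_\vr\Phi-a\,\partial_a\Phi=-\vr\,\xi_R'\Psi_\delta+a^2\xi_R\Psi_\delta' .
\]
We apply Lemma~\ref{lm_DL} and use $\av{z}=\Div\vu$. For a.e.\ $\tau$ this yields
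\begin{equation}\label{RE}
\int_{\tor}\Phi(\tau)\dx=-\int_0^\tau\!\!\int_{\tor}\vr\,\xi_R'\Psi_\delta\Div\vu\dxdt
-\int_0^\tau\!\!\int_{\tor}\xi_R\Psi_\delta'\,a\av{(\sqrt r-a)z}\dxdt .
\end{equation}

The first term on the right is at most $\frac2R\norm{\vr}_{L^2(Q)}\norm{\Div\vu}_{L^2(Q)}$. Where $\xi_R\Psi_\delta'\ne0$, we have $e^{-2R}\le\vr\le e^{2R}$ and $\eta\le1/2$. Thus $\vr/2\le a^2\le\vr$, and $a$ lies in a compact subinterval of $(0,\infty)$ that depends only on $R$. By Lemma~\ref{lm_cov} and $H=\vr\eta$, the second term is at most
\[
C_R\int_Q\vr\,\eta\Psi_\delta'(\eta)\dxdt\le\frac{2C_R}{|\log\delta|}\norm{\vr}_{L^1(Q)} .
\]
We integrate \eqref{RE} in $\tau$ and let $\delta\to0$ with $R$ fixed. Since $\Psi_\delta(\eta)\to1_{\{\eta>0\}}$,
\[
\int_Q\vr\,\xi_R(\log\vr)\,1_{\{H>0\}}\dxdt\le\frac{2T}{R}\norm{\vr}_{L^2(Q)}\norm{\Div\vu}_{L^2(Q)} .
\]
Letting $R\to\infty$ gives $\vr\,1_{\{H>0\}}=0$. As $H\le\vr$, we conclude that $H=0$.

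Hence $r=\vr$ holds $\cV_{t,x}$-almost surely. The functions averaged in \eqref{dwE}--\eqref{dwM} are affine in $z$, so $(\vr,\vu)$ satisfies Definition~\ref{WS}.
\end{proof}

\subsection{Strong convergence for the Dirichlet problem}

The estimates of Section~\ref{sec-conv} for the pressure are local in $\Of$, because the penalized velocity does not vanish on $\partial\Of$. The limit velocity does vanish there, and this allows an estimate up to the wall. It is proved in Appendix~\ref{app-L2}.

\begin{Lemma}[Square integrability]\label{lm_L2}
Under \eqref{P1} and \eqref{P3}, every DW solution satisfies $\vr\in L^2(Q)$.
\end{Lemma}

\begin{Theorem}[{\bf Existence and strong convergence}]\label{THM3}
Let $\Of$ be a bounded Lipschitz domain in $\R^d$, $d=2,3$, or let $\Of=\tor$. Let the pressure satisfy \eqref{P1}, \eqref{P2} and \eqref{P3}, and let the data satisfy \eqref{ic}. Then for every $T>0$ the Navier--Stokes system \eqref{pde} has a weak solution $(\vr,\vu)$ in the sense of Definition~\ref{WS}.

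Moreover, under \eqref{eps} a subsequence of the solutions of \eqref{S} converges to such a weak solution:
\begin{align*}
\vr_N&\to\vr\quad\text{strongly in }L^1(Q)\text{ and in }L^\gamma((0,T)\times K)\text{ for every compact }K\subset\Of,\\
\vu_N&\to\vu\quad\text{weakly in }L^2(0,T;W^{1,2}(\tor;\R^d)).
\end{align*}
\end{Theorem}

\begin{proof}
Lemma~\ref{lm_ex} and Theorem~\ref{THM1} give a DW solution. By Lemma~\ref{lm_L2} and Theorem~\ref{THM2} it is a weak solution, and the Young measure of $\vr_N$ is a Dirac mass. Hence $\vr_N\to\vr$ in measure. Vitali's theorem and Lemmas~\ref{lm_ub} and \ref{lm_equi} give the strong convergence.
\end{proof}

\begin{Remark}
For $d=3$ and $3/2<\gamma<9/5$ we do not prove existence. In that range Theorems~\ref{THM1} and \ref{THM2} yield a DW solution, which is a weak solution if its density is square integrable. Our argument is also qualitative: it does not give the logarithmic modulus of continuity of the density obtained in \cite{BJ} under \eqref{BJ}.
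\end{Remark}

\section{Examples}\label{sec-ex}

\subsection{Example 1: Oscillating pressure laws}

The law $p(r)=r^2(2+\sin r)$ has $\gamma=2$, and $p'$ is negative on an unbounded set. In \eqref{BJ} it requires $\tilde\gamma\ge3$, hence $\gamma>12/5$ for $d=3$ and $\gamma>2$ for $d=2$. The law $p(r)=r^\gamma(2+\sin e^r)$ satisfies \eqref{BJ} for no $\tilde\gamma$. Theorem~\ref{THM3} applies to the first law, and to the second for every $\gamma$ in the range \eqref{P3}.

\subsection{Example 2: A H\"older continuous pressure}

Condition \eqref{P2} cannot be replaced by H\"older continuity in Theorem~\ref{THM2}. We use a two-phase state of the kind studied in \cite{Serre,Tz}. Let $\Of=\tor$, $\vr_0=1$, $\vu_0=0$ and $0<\alpha<1$. Choose a locally H\"older continuous $p$ satisfying \eqref{P1} and
\[
p\big(1/(1+s)\big)=1+\operatorname{sgn}(s)|s|^\alpha\qquad\text{for }|s|\le1/2 .
\]
The equation $\mu_*s'=(1-s^2)s^\alpha$ has a solution with $s(0)=0$ and $0<s\le1/2$ on some interval $(0,T]$. Put
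\[
\vu=0,\qquad\cV_{t,x}=\sum_\pm\frac{1\pm s}{2}\,\delta_{(r_\pm,z_\pm)},\qquad r_\pm=\frac1{1\pm s},\qquad z_\pm=\frac{\pm s'}{1\pm s}.
\]
Then $\vr=1$ and $\av{z}=0$. Differentiation gives $\frac{\rm d}{{\rm d}t}\av{b}=\av{(b-rb')z}$, which is \eqref{dwC}. Equation \eqref{dwM} holds because $\av{p}$ does not depend on $x$. Next,
\[
p(r_\pm)-\mu_*z_\pm=1+s^{1+\alpha}
\]
for both signs. This implies \eqref{dwF}, and also $\frac{\rm d}{{\rm d}t}\av{\cP}=-\av{pz}=-\mu_*\av{z^2}\le0$. Hence $(\cV,\vu)$ is a DW solution with constant initial data and $H>0$ for all $t>0$. The example concerns compactness only; the constant state is a weak solution for the same data.

\appendix

\section{Preliminaries}

We first recall the renormalization lemma of DiPerna and Lions. It follows by spatial mollification from their commutator lemma \cite[Lemma II.1]{DL}.

\begin{Lemma}[\cite{DL}]\label{lm_DL}
Let $\vu\in L^2(0,T;W^{1,2}(\tor;\R^d))$. Let $w\in L^2(Q;\R^n)$ be a weak solution of $\partial_tw_i+\Div(w_i\vu)=f_i\in L^1(Q)$ with initial value $w_0\in L^1(\tor;\R^n)$. Suppose that $w$ and $w_0$ take values in a closed convex set on which $\Phi$ is $C^1$ with bounded gradient. Then for a.e.\ $\tau$
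\begin{multline*}
\int_{\tor}\big(\Phi(w(\tau))-\Phi(w_0)\big)\dx\\
=\int_0^\tau\!\!\int_{\tor}\Big(\nabla\Phi(w)\cdot f+\big(\Phi(w)-w\cdot\nabla\Phi(w)\big)\Div\vu\Big)\dxdt .
\end{multline*}
\end{Lemma}

The second tool is the Bogovskii operator; see \cite[Section III.3]{Galdi} and \cite[Section 3.3]{NS}.

\begin{Lemma}[\cite{Galdi,NS}]\label{lm_B}
On a bounded Lipschitz domain $\Of$ there is a linear operator $\cB$ with $\Div\cB f=f-|\Of|^{-1}\int_{\Of}f\dx$ and the following properties for $1<s<\infty$. It is bounded from $L^s$ to $W^{1,s}_0$. It maps $C_c^\infty$ functions of zero mean to $C_c^\infty$ fields. If $\bm F\in L^s$, $\Div\bm F\in L^2$ and $\bm F$ has zero normal trace, then $\norm{\cB\Div\bm F}_{L^s}\le C\norm{\bm F}_{L^s}$.
\end{Lemma}

For $\Of=\tor$ we take $\cB=\nabla\Delta^{-1}$. Finally, we need a simple commutator estimate. We write $[w,\mathcal M]f=w\,\mathcal Mf-\mathcal M(wf)$ and fix $s_0\in[6,\infty)$ with $1/6+1/s_0<1/q'$.

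\begin{Lemma}\label{lm_com}
Let $\mathcal M$ be a Fourier multiplier on $\tor$ whose norm on $L^s$ is at most $C_s$ for all $1<s<\infty$. Suppose that its symbol is Lipschitz with constant $C_0/\Lambda$, where $\Lambda\ge1$. Then
\[
\norm{[w,\mathcal M]f}_{L^{q'}}\le C\Lambda^{-\kappa}\norm{w}_{W^{1,2}}\norm{f}_{L^{s_0}},
\]
where $\kappa>0$ depends only on $q$ and $s_0$, and $C$ also on $C_0$ and the $C_s$.
\end{Lemma}

\begin{proof}
Split $w=w_1+w_2$ into the frequencies $|k|\le R$ and $|k|>R$. By Plancherel's theorem, $[e^{2\pi{\rm i}k\cdot x},\mathcal M]$ has norm at most $C_0|k|/\Lambda$ on $L^2$. Therefore
\[
\norm{[w_1,\mathcal M]f}_{L^2}\lesssim\Lambda^{-1}\sum_{|k|\le R}|k||\hat w_k|\norm{f}_{L^2}\lesssim R^{3/2}\Lambda^{-1}\norm{\nabla w}_{L^2}\norm{f}_{L^2}.
\]
By H\"older's inequality,
\[
\norm{[w_2,\mathcal M]f}_{L^{3/2}}\lesssim\norm{w_2}_{L^2}\norm{f}_{L^6}\lesssim R^{-1}\norm{\nabla w}_{L^2}\norm{f}_{L^6}.
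\]
The choice $R=\Lambda^{2/5}$ gives the factor $\Lambda^{-2/5}$ in $L^{3/2}$. Also, $\norm{[w,\mathcal M]f}_{L^s}\lesssim\norm{w}_{L^6}\norm{f}_{L^{s_0}}$ for $1/s=1/6+1/s_0$. Since $3/2<q'<s$, interpolation completes the proof.
\end{proof}

\section{Proof of solvability}\label{app-ex}

Here we prove Lemma~\ref{lm_ex}. We drop the index $N$ from the unknowns, and constants may depend on $N$ and $\epsilon$.

\paragraph{Step 1 -- reformulation.}
Let $U[\vr,\vv]$ be the right-hand side of \eqref{slave}. Applying $I-\Pi$ and $\Pi$ to \eqref{SM}, and using \eqref{SC}, we see that \eqref{SM} with $\vv=J\vu$ is equivalent to $\vu=U[\vr,\vv]$ together with
\[
\Pi(\vr\,\partial_t\vv)=J^{-1}\Pi\big(\Div\bS(\nabla\vu)-\nabla p_N(\vr)\big)-\Pi\big(\vr\,\vu\cdot\nabla\vv+\epsilon^{-1}1_{\Os}\vv\big).
\]
If $\inf\vr>0$, the map $\bm w\mapsto\Pi(\vr\bm w)$ is positive definite on $X_N$. The last equation then takes the form $\partial_t\vv=V[\vr,\vv]$.

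Consider a set of pairs $(\vr,\vv)$ on which $\norm{\vr}_{W^{1,4}}$, $\norm{1/\vr}_{L^\infty}$ and $|\vv|$ are bounded. On such a set $U$ is bounded in $W^{2,4}\subset W^{1,\infty}$ and $V$ is bounded in $X_N$. Moreover, $U$ and $V$ are Lipschitz from $L^2\times X_N$ to $W^{1,2}$ and $X_N$, respectively.

\paragraph{Step 2 -- local existence.}
Let $(\vr^0,\vv^0)$ be the initial value. Let $\mathcal S$ be the closed subset of $C([0,t_0];L^2\times X_N)$ given by
\[
\tilde\vr\ge\tfrac12\min\vr^0,\qquad\norm{\tilde\vr}_{W^{1,4}}\le2\norm{\vr^0}_{W^{1,4}},\qquad|\tilde\vv-\vv^0|\le1 .
\]
For $(\tilde\vr,\tilde\vv)\in\mathcal S$ put $\tilde\vu=U[\tilde\vr,\tilde\vv]$. Solve $\partial_t\vr+\Div(\vr\tilde\vu)=0$ by characteristics, and set $\vv=\vv^0+\int_0^tV[\tilde\vr,\tilde\vv]$. Then
\begin{equation}\label{grad}
\frac{\rm d}{{\rm d}t}\norm{\nabla\vr}_{L^4}\le C\norm{\nabla\tilde\vu}_{L^\infty}\norm{\nabla\vr}_{L^4}+\norm{\vr}_{L^\infty}\norm{\nabla\Div\tilde\vu}_{L^4},
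\end{equation}
and $\log\vr$ changes along characteristics at the rate $-\Div\tilde\vu$. Hence $(\vr,\vv)\in\mathcal S$ if $t_0$ is small. For two such solutions,
\begin{align*}
\frac{\rm d}{{\rm d}t}\norm{\vr_1-\vr_2}_{L^2}&\le C\norm{\vr_1-\vr_2}_{L^2}+\norm{\Div(\vr_2(\tilde\vu_1-\tilde\vu_2))}_{L^2}\\
&\le C\norm{\vr_1-\vr_2}_{L^2}+C\norm{\tilde\vu_1-\tilde\vu_2}_{W^{1,2}} .
\end{align*}
The map is therefore a contraction for small $t_0$. The time $t_0$ depends only on upper bounds for $\norm{\vr^0}_{W^{1,4}}$, $\norm{1/\vr^0}_{L^\infty}$ and $|\vv^0|$.

\paragraph{Step 3 -- continuation.}
We bound these three quantities on any interval of existence in $[0,T]$. By \eqref{E}, $p_N(\vr)$ is bounded in $L^\infty L^1$ and $\nabla\vu$ in $L^2L^2$. By \eqref{slave},
\[
\mu_*\Div\vu=p_N(\vr)-\Pi\big(p_N(\vr)-\mu_*\Div\vu\big).
\]
The last term is a trigonometric polynomial, so it is bounded in $L^2L^\infty$. Since $p_N$ is bounded below, integration along characteristics bounds $\vr$ from above. Then $p_N(\vr)$ is bounded, and the same argument bounds $\vr$ from below. Now \eqref{E} bounds $|\vv|$.

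Put $y=e+\norm{\nabla\vr}_{L^4}$. We use the logarithmic inequality of Beale--Kato--Majda type \cite{BKM}
\[
\norm{\nabla^2\Delta^{-1}f}_{L^\infty}\le C+C\norm{f}_{L^\infty}\log(e+\norm{\nabla f}_{L^4})\qquad\text{for $f$ of zero mean.}
\]
It follows by bounding the first $n$ dyadic blocks by $Cn\norm{f}_{L^\infty}$ and the rest by $C2^{-n/4}\norm{\nabla f}_{L^4}$. With \eqref{slave} it gives $\norm{\nabla\vu}_{L^\infty}\le C\log y$. Also $\norm{\nabla\Div\vu}_{L^4}\le Cy$. By \eqref{grad}, $y'\le Cy\log y$. Hence $y$ stays bounded, and the solution extends to $[0,T]$. \qed

\section{Proof of the flux estimate}\label{app-flux}

We prove Lemma~\ref{lm_flux}. We drop the index $N$ from the unknowns, assume $\norm{b}_{\fB}\le1$, write $w=b(\vr)$, and sum over repeated indices. Constants may depend on $\zeta$, but not on $b$ or $\Lambda$.

\paragraph{Step 1 -- the test function.}
Let $\cA=\nabla(\Delta-\Lambda^2)^{-1}$ and $\cR_{ij}=\partial_j\cA_i$. Then $\Div\cA=I-\cK_\Lambda$. The kernel of $\cA$ has $L^1$ norm at most $C/\Lambda$, and $\cA:L^2\to W^{1,2}$ is bounded uniformly in $\Lambda$. As $2<q'<6$, interpolation gives, for some $\kappa>0$,
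\begin{equation}\label{A}
\norm{\cA f}_{L^\infty}\lesssim\Lambda^{-1}\norm{f}_{L^\infty},\qquad\norm{\cA f}_{L^{q'}}\lesssim\Lambda^{-\kappa}\norm{f}_{L^2}.
\end{equation}
The operator $\cK_\Lambda$ is a contraction in every $L^s$. Hence $\cR_{ij}=\partial_i\partial_j\Delta^{-1}(I-\cK_\Lambda)$ is bounded on $L^s$, $1<s<\infty$, uniformly in $\Lambda$. Its symbol $4\pi^2k_ik_j/(4\pi^2|k|^2+\Lambda^2)$ is Lipschitz with constant $C/\Lambda$. So Lemma~\ref{lm_com} applies to $\cR_{ij}$. It also applies to $J$, with $N$ in place of $\Lambda$.

Put $\vps=\cA w$ and $\vp=\zeta\vps$. By \eqref{ren},
\[
\partial_t\psi_i=-\cR_{ij}(u_jw)+\cA_iS,\qquad S=(b(\vr)-\vr b'(\vr))\Div\vu,\qquad\norm{S}_{L^2(Q)}\lesssim1 .
\]
With $W_{ij}=\partial_ju_i-\partial_iu_j$ we have $(\Div\bS)_i=\mu_*\partial_i\Div\vu+\mu\,\partial_jW_{ij}$. Testing \eqref{SM} with $\vp$ gives
\begin{multline*}
\int_QG\Div\vp\dxdt=-\int_Qm_i\big(J\partial_t\varphi_i+u_jJ\partial_j\varphi_i\big)\dxdt\\
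+\mu\int_QW_{ij}\partial_j\varphi_i\dxdt+\frac1\epsilon\int_0^T\!\!\int_{\Os}\vv\cdot J\vp\dxdt .
\end{multline*}

\paragraph{Step 2 -- lower order terms.}
The functions $G$, $\vm$, $\vm\otimes\vu$ and $W$ are bounded in $L^1(Q)$. By \eqref{A}, all terms in which a derivative falls on $\zeta$ are $O(\Lambda^{-1})$. Since $W$ is antisymmetric and $\nabla\vps$ is symmetric, $W_{ij}\partial_j\psi_i=0$. The friction is $O(\omega_N)$ by \eqref{pen}. Finally,
\[
\Big|\int_Q\vm\cdot J(\zeta\cA S)\dxdt\Big|\lesssim\norm{\vm}_{L^\infty L^q}\Lambda^{-\kappa}\norm{S}_{L^2(Q)}\lesssim\Lambda^{-\kappa}.
\]

\paragraph{Step 3 -- convective terms.}
Up to these errors, $\int_Q\zeta G(I-\cK_\Lambda)w\dxdt$ equals
\begin{multline*}
-\int_Qm_i\Big(u_jJ(\zeta\cR_{ij}w)-J\big(\zeta\cR_{ij}(u_jw)\big)\Big)\dxdt\\
=-\int_Qm_i\Big([u_j,J](\zeta\cR_{ij}w)+J\big(\zeta[u_j,\cR_{ij}]w\big)\Big)\dxdt .
\end{multline*}
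Both $w$ and $\cR_{ij}w$ are bounded in $L^\infty L^{s_0}$. By Lemma~\ref{lm_com}, and after decreasing $\kappa$ if necessary, the last integral is bounded by
\[
C\norm{\vm}_{L^\infty L^q}\norm{\vu}_{L^2W^{1,2}}\big(N^{-\kappa}+\Lambda^{-\kappa}\big).
\]
This proves \eqref{flux}. \qed

\section{Proof of square integrability}\label{app-L2}

We prove Lemma~\ref{lm_L2} by the Bogovskii test function of \cite{Lions,NS}, applied to averaged quantities. There is nothing to prove for $\gamma\ge2$. So let $\gamma<2$ and put $\theta=2-\gamma\in(0,1/2)$. By \eqref{P3} there is $\sigma\in(2,\infty)$, with $\sigma=6$ if $d=3$, such that $W^{1,2}\subset L^\sigma$ and
\begin{equation}\label{exp}
\frac1\gamma+\frac\theta\gamma+\frac2\sigma\le1 .
\end{equation}

\paragraph{Step 1 -- the test function.}
Let $b=b_k^\theta$, $w=\av{b}$ and $S=\av{(b-rb')z}$. By \eqref{dwC}, $\partial_tw+\Div(w\vu)=S$ in $Q$. Jensen's inequality gives $0\le w\le\vr^\theta$ and $|S|\le\vr^\theta\av{z^2}^{1/2}$. In particular, $w$ and $S$ vanish in $\Os$. Uniformly in $k$,
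\[
\norm{w}_{L^\infty L^{\gamma/\theta}}+\norm{w\vu}_{L^2L^{s_1}}+\norm{S}_{L^2L^{s_2}}\le C,\qquad\frac1{s_1}=\frac\theta\gamma+\frac1\sigma,\quad\frac1{s_2}=\frac\theta\gamma+\frac12 .
\]
For fixed $k$, we also have $w\in L^\infty(Q)$ and $S\in L^2(Q)$.

Let $\phi\in C_c^\infty((0,T))$ with $0\le\phi\le1$ and $\norm{\phi'}_{L^1}\le2$. Denote mollification in time by the index $\delta$, and take $\vp=\phi\,\cB w_\delta$ in \eqref{dwM}. To justify this choice, approximate $w_\del{}$ minus its mean, boundedly and almost everywhere together with its time derivative, by smooth functions of zero mean with compact support in $\Of$. The pressure term converges by dominated convergence, and the other terms by Lemma~\ref{lm_B}.

\paragraph{Step 2 -- estimates.}
The field $(w\vu)_\delta$ vanishes in $\Os$, and its divergence on $\tor$ equals $S_\delta-\partial_tw_\delta\in L^2$. Thus it has zero normal trace on $\partial\Of$. Since $W^{1,s_2}\subset L^{s_1}$, Lemma~\ref{lm_B} shows that
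\[
\partial_t\cB w_\delta=-\cB\Div(w\vu)_\delta+\cB S_\delta
\]
is bounded in $L^2L^{s_1}$, uniformly in $k$ and $\delta$. Likewise, $\cB w_\delta$ is bounded in $L^\infty W^{1,\gamma/\theta}$. As $\gamma/\theta>3$, it is bounded in $L^\infty(Q)$ and its gradient in $L^2(Q)$.

Since $\vr\in L^\infty L^\gamma$ and $\vu\in L^2L^\sigma$, condition \eqref{exp} bounds the integrals of $\vr|\vu||\partial_t\cB w_\delta|$ and $\vr|\vu|^2|\nabla\cB w_\delta|$. The term with $\phi'$ is bounded because $\vr\vu\in L^\infty L^1$. The viscous term is bounded, and so is the product of $\av{p}$ with the mean of $w_\delta$. Hence
\[
\int_Q\phi\av{p}w_\delta\dxdt\le C
\]
with $C$ independent of $\phi$, $k$ and $\delta$.

We let $\delta\to0$ and use \eqref{P1}. Then we let $\phi\uparrow1$ and $k\to\infty$, by monotone convergence. The Cauchy--Schwarz inequality for $\cV_{t,x}$ finally gives
\[
\int_Q\vr^2\dxdt\le\int_Q\av{r^\gamma}\av{r^{2-\gamma}}\dxdt\le C .
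\]
This completes the proof. \qed

\end{document}
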